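\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title[Constant $Q$-curvature beyond positivity]{The constant $Q$-curvature problem beyond positivity of the Paneitz operator: existence and nonexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed manifold of dimension $n\ge5$ with Yamabe constant $Y>0$, a conformal metric of constant $Q$-curvature is known to exist when the Paneitz operator is nonnegative. We prove existence whenever the infimum of the normalized total $Q$-curvature exceeds $-\kappa_nY^2$, with an explicit $\kappa_n>0$. The proof rests on a weak Harnack inequality for $P+W$ with $\|W_+\|_{n/4}<\kappa_nY^2$, which extends the maximum principle of Gursky and Malchiodi. In that inequality $\kappa_n$ is asymptotically sharp. We also show that $Y>0$ alone does not suffice: every metric on every closed manifold of dimension $n\ge5$, including the round sphere, is a $C^1$ limit of metrics whose conformal classes contain no metric of constant $Q$-curvature.
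\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge5$, and
\[
p=\frac{n+4}{n-4},\qquad a=\frac{n-2}{2},\qquad J=\frac{R}{2(n-1)},\qquad A=\frac{\Ric-Jg}{n-2}.
\]
The conformal Laplacian is $L=-\Delta+aJ$. The $Q$-curvature and the Paneitz operator are
\[
Q=-\Delta J-2|A|^2+\frac n2J^2,\qquad
Pu=\Delta^2u+\dv\big((4A-(n-2)Jg)\nabla u\big)+\frac{n-4}2Qu .
\]
The metric $u^{4/(n-4)}g$ has $Q$-curvature $\frac2{n-4}u^{-p}Pu$. So the constant $Q$-curvature problem asks for a \emph{positive} solution of $Pu=\lambda u^p$. Write $E(u)=\int uPu$, extended to $H^2(M)$, and define the conformal invariants
\[
Y=\inf_{\varphi\ne0}\frac{\int\varphi L\varphi}{\|\varphi\|_{2n/(n-2)}^2},\qquad
Y_4=\inf_{u\ne0}\frac{E(u)}{\|u\|_{p+1}^2},\qquad
Y_4^+=\inf_{0<u\in C^\infty}\frac{E(u)}{\|u\|_{p+1}^2}\ \ge Y_4 .
\]
Thus $Y_4^+$ is the infimum of $\frac{n-4}2\operatorname{Vol}^{-(n-4)/n}\int Q$ over the conformal class $[g]$. A function is \emph{semi-positive} if it is nonnegative and not identically zero.

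\subsection*{Previous results}
Gursky and Malchiodi \cite{GM} assumed that $R\ge0$ and $Q$ is semi-positive. They proved that $P$ is positive and satisfies the strong maximum principle, and that $[g]$ contains a metric of constant positive $Q$-curvature and positive scalar curvature. Hang and Yang \cite{HY1,HY2} obtained the maximum principle and existence with $Y>0$ in place of $R\ge0$. Gursky, Hang and Lin \cite{GHL} for $n\ge6$, and Li \cite{Li} for $n\ge5$, showed that $Y>0$ and $Y_4>0$ yield a conformal metric with $R>0$ and $Q>0$. Li also showed that the hypotheses of \cite{GM} and \cite{HY2} are equivalent. Hang \cite{H} then proved that if $Y>0$, there is always a conformal metric with $R>0$ whose $Q$-curvature has everywhere the sign of $Y_4$ (positive, zero or negative).

The best general existence theorem known to us is therefore that \emph{the problem is solvable if $Y>0$ and $Y_4\ge0$}. In the other direction, \cite{H} reports examples with $Y<0$ in which no conformal metric has $Q>0$, $Q<0$ or $Q\equiv0$. By Hang's theorem this obstruction cannot occur when $Y>0$.

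\subsection*{New results}
Set
\[
\kappa_n=\frac{16\,n\,(n-4)^3}{(n-2)^3\,(n^3-10n^2+28n+8)} .
\]
For example $\kappa_5=80/621$ and $\kappa_6=3/8$, and $n^2\kappa_n\to16$.

\begin{theorem}[Existence]\label{T1}
Suppose that $Y>0$ and $Y_4^+>-\kappa_nY^2$. Then $Y_4^+$ is attained by a smooth positive function. In particular $[g]$ contains a metric of constant $Q$-curvature, of the same sign as $Y_4^+$. If moreover $-\kappa_nY^2/p<Y_4^+\le0$, this is the only metric of constant $Q$-curvature in $[g]$, up to scaling.
\end{theorem}

The new range is $Y_4^+<0$, where $P$ has a negative eigenvalue. In that range we make no claim about the sign of the scalar curvature of the solution. When $Y<0$, metrics of constant negative $Q$-curvature need not be unique \cite{BPS}.

In the setting of \cite{GM}, the sign condition on $Q$ can now be replaced by an integral bound on its negative part $Q_-=\max(-Q,0)$.

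\begin{corollary}\label{C1}
If $R\ge0$ and $\frac{n-4}2\|Q_-\|_{n/4}<\kappa_nY^2$, then $[g]$ contains a metric of constant $Q$-curvature.
\end{corollary}

The new range is nonempty in every dimension. On the product of $S^{n-2}$ with a closed surface of curvature $-t$, the constant $Q$ is positive for small $t$ and negative when $R=0$. So for suitable $t$ we have $R>0$ and $Q$ slightly negative. All $C^4$-nearby metrics then satisfy the corollary and have $Y_4^+<0$.

The main tool is the following.

\begin{theorem}[Harnack inequality and maximum principle]\label{T2}
Let $Y>0$, and let $W\in L^\infty(M)$ satisfy $\|W_+\|_{n/4}<\kappa_nY^2$. Differential inequalities are meant in the sense of distributions.
\begin{enumerate}
\item[(i)] There is $c>0$ such that every $u\in L^2$ with $u\ge0$ and $(P+W)u\ge0$ satisfies $u\ge c\int_Mu$ almost everywhere.
\item[(ii)] Suppose that some continuous $\varphi>0$ has $(P+W)\varphi\ge0$ and $(P+W)\varphi\ne0$. Then every continuous $u$ with $(P+W)u\ge0$ is positive or identically zero. Such a $\varphi$ exists if $\frac{n-4}2Q+W$ is semi-positive, or if $P+W$ is positive definite.
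\end{enumerate}
The constant is asymptotically sharp: if $\kappa_n^*$ is the largest constant that can replace $\kappa_n$ here, then $\kappa_n^*/\kappa_n\to1$ as $n\to\infty$.
\end{theorem}

The maximum principles of \cite{GM,HY1} are the case $W=0$, $\varphi=1$. Finally, the lower bound on $Y_4^+$ in Theorem \ref{T1} cannot be dropped.

\begin{theorem}[Nonexistence]\label{T3}
For every $(M,g)$ there are smooth metrics $g_k\to g$ in $C^1$, with $Y(g_k)\to Y(g)$, such that no smooth metric in some $C^2$-neighbourhood of $g_k$ is conformal to a metric of constant $Q$-curvature.
\end{theorem}

In particular, for every $n\ge5$ the problem has no solution for a nonempty open set of metrics of positive scalar curvature on $S^n$. So the optimal constant in Theorem \ref{T1} is positive and finite. We do not determine it.

\subsection*{Sources of ideas}
Hang and Yang \cite{HY1} observed that $G^{(n-4)/(n-2)}$, where $G$ is the Green's function of $L$, is a subsolution of $P$ away from the pole, because the associated metric is scalar-flat. We replace that metric by one of slightly negative scalar curvature, chosen so that its $Q$-curvature absorbs $W$. The sliding argument for Theorem \ref{T2}(ii) and the Bochner computation for Corollary \ref{C1} are adapted from \cite{GM}. Theorem \ref{T3} uses high-frequency waves like those in the backreaction problem of general relativity \cite{Bu}, together with the classical virial and Pohozaev identities.

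\section{Preliminaries}

We use G\aa rding's inequality $E(u)\ge c\|u\|_{H^2}^2-C\|u\|_2^2$ and standard elliptic estimates freely. Let $\cC=\{u\in H^2:u\ge0\}$. Smooth positive functions are dense in $\cC$ (apply the heat semigroup), so $Y_4^+$ is also the infimum over $\cC\setminus\{0\}$.

Let $\Pi$ be the orthogonal projection onto $\ker P$. Then $u=\Pi u+\int\Gamma(\cdot,y)Pu(y)\,dy$, where $\Gamma$ is smooth off the diagonal. Near the diagonal, $\Gamma$ is asymptotic to a positive multiple of $d(x,y)^{4-n}$, and $\nabla^j\Gamma=O(d^{4-n-j})$. These kernels are integrable for $j\le3$, and one has the standard interior estimate
\begin{equation}\label{L1}
\sum_{j\le3}\delta^j\int_{B(x,3\delta)}|\nabla^ju|\le C\Big(\delta^4|Pu|\big(B(x,4\delta)\big)+\int_{B(x,4\delta)}|u|\Big)
\end{equation}
for small $\delta$, whenever $Pu$ is a measure.

\begin{lemma}\label{sup}
If $u\in\cC$, $Pu\in L^1$ and $Pu\le\Lambda u$ for a constant $\Lambda\ge0$, then $\|u\|_\infty\le C(g,\Lambda)\|u\|_1$.
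\end{lemma}

\begin{proof}
Choose $C_0$ with $\Gamma+C_0\ge0$. Since $\int Pu=\frac{n-4}2\int Qu$,
\[
u=\Pi u-C_0\int Pu+\int(\Gamma+C_0)Pu\le C\|u\|_1+\Lambda\int(\Gamma+C_0)u .
\]
Iterate this inequality. A finite iterate of a kernel of size $O(d^{4-n})$ is bounded.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Put
\[
\beta=\frac{n-2}n,\qquad\gamma=1-\frac2a,\qquad\theta_s=\frac{4(s-1)}{s^2}\le1,\qquad\theta=\theta_a=\frac{8(n-4)}{(n-2)^2},
\]
\[
b=a+\beta-a\theta=\frac{n^3-10n^2+28n+8}{2n(n-2)}\ge\beta .
\]
Then $\kappa_n=\frac{n-4}2\cdot\frac{\theta^2}{4b}$. Since $|A|^2\ge J^2/n$ and $\frac n2-\frac2n=a+\beta$, every metric satisfies
\begin{equation}\label{QJ}
Q\le-\Delta J+(a+\beta)J^2 .
\end{equation}

\subsection{A second-order system}

\begin{lemma}\label{system}
Let $\Omega$ be a compact connected Riemannian $n$-manifold with nonempty smooth boundary. Suppose that $Y>0$ and
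\begin{equation}\label{Sob}
Y\|\varphi\|_{2n/(n-2)}^2\le\int_\Omega|\nabla\varphi|^2\qquad\text{for all }\varphi\in H_0^1(\Omega).
\end{equation}
Let $0\le w\in L^\infty(\Omega)$ satisfy $\|w\|_{n/4}\le\theta^2Y^2/(4b)$, and $\|w\|_t\le N$ for $n/5\le t\le n/3$. Then there are functions $\zeta$ and $F\ge0$, in $W^{2,q}(\Omega)$ for all $q<\infty$, such that
\begin{equation}\label{sys}
\Delta\zeta=am\zeta,\qquad-\Delta F=\beta mF+w\zeta^\gamma
\end{equation}
with $m=F\zeta^{-\gamma}$, and $\ell\le\zeta\le1$. The constant $\ell>0$ depends only on $n$, $Y$, $N$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $n,Y,N$. Let $\rho=\theta Y/(2b)$, so that $\beta\rho\le Y/2$. For $s>1$ put
\[
q_s=\frac{sn}{n-2},\qquad\frac1{t_s}=1-\frac{s-1}{q_s},\qquad\sigma_s=\theta_sY-(a+\beta-a\theta_s)\rho .
\]
Then $q_a=n/2$, $t_a=n/4$ and $\sigma_a=\theta Y/2$. Fix $1<s_-<a<s_+$ so close to $a$ that, for $s=s_\pm$,
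\[
\sigma_s\ge\theta Y/4,\qquad|2-2s/a|\le1,\qquad n/5\le t_s\le n/3 .
\]
Write $q_\pm=q_{s_\pm}$. For $K\ge1$ consider the closed bounded convex set
\[
\cK=\{m\in L^{q_+}(\Omega):m\ge0,\ \|m\|_{n/2}\le\rho,\ \|m\|_{q_-}\le K,\ \|m\|_{q_+}\le K\}.
\]
For $m\in\cK$, the operators $-\Delta+am$ and $-\Delta-\beta m$ are coercive on $H_0^1$ by \eqref{Sob}. Hence they obey the weak maximum principle. As $q_+>n/2$, their Dirichlet problems are uniquely solvable in $W^{2,q_+}$, which embeds compactly in $C(\Omega)$.

\emph{Step 1: a lower bound for $\zeta$.} Given $m\in\cK$, solve $\Delta\zeta=am\zeta$ with $\zeta=1$ on $\partial\Omega$, and $-\Delta U=m$ with $U=0$ on $\partial\Omega$. Since $(-\Delta+am)e^{-aU}=-a^2|\nabla U|^2e^{-aU}\le0$, we have $e^{-aU}\le\zeta\le1$.

Let $\cG$ be the Dirichlet Green's function with pole $y$, and let $\nu=n/(n-2)$. We have $\int|\nabla\min(\cG,\tau)|^2=\tau$, so \eqref{Sob} gives $|\{\cG>\tau\}|\le(Y\tau)^{-\nu}$. The conjugate exponents satisfy $q_+'<\nu<q_-'$. Hence, for some $\alpha=\alpha(n)>0$ and all $\tau\ge1$,
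\[
\|\cG\one_{\{\cG>\tau\}}\|_{q_+'}+\|\cG\one_{\{\cG<1/\tau\}}\|_{q_-'}\le C\tau^{-\alpha},\qquad
\|\cG\one_{\{1/\tau\le\cG\le\tau\}}\|_\nu\le C(1+\log\tau)^{1/\nu}.
\]
Taking $\tau=K^{1/\alpha}$ gives $U(y)=\int\cG m\le C(1+\log K)^{1/\nu}$. Since $\nu>1$, it follows that
\begin{equation}\label{zlow}
1/\min\zeta\le CK^{1/2}.
\end{equation}

\emph{Step 2: an invariant set.} With this $m$ and $\zeta$, let $F\ge0$ solve the second equation of \eqref{sys} with $F=0$ on $\partial\Omega$. Put $\tilde m=F\zeta^{-\gamma}$. The map $m\mapsto\tilde m$ is continuous and compact from $\cK$ to $L^{q_+}$.

The function $f=F/\zeta=\tilde m\zeta^{-2/a}$ satisfies
\begin{equation}\label{feq}
-\dv(\zeta^2\nabla f)=-\zeta\Delta F+F\Delta\zeta=(a+\beta)m\zeta^2f+w\zeta^{1+\gamma}.
\end{equation}
Test with $(f+\tau)^{s-1}-\tau^{s-1}$ and let $\tau\downarrow0$. We obtain $f^{s/2}\in H_0^1$ and, with $\varphi=\zeta f^{s/2}$,
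\[
\theta_s\int\zeta^2|\nabla f^{s/2}|^2\le(a+\beta)\int m\varphi^2+\int w\zeta^{1+\gamma}f^{s-1}.
\]
The equation for $\zeta$ gives $\int\zeta^2|\nabla f^{s/2}|^2=\int|\nabla\varphi|^2+a\int m\varphi^2$. Now use \eqref{Sob} and $\|m\|_{n/2}\le\rho$, and express $f$ through $\tilde m$:
\begin{equation}\label{key}
\sigma_s\big\|\zeta^{2-2s/a}\tilde m^s\big\|_\nu\le\int w\,\zeta^{2-2s/a}\tilde m^{s-1}.
\end{equation}
For $s=a$ the power of $\zeta$ disappears, and H\"older's inequality gives
\[
\|\tilde m\|_{n/2}\le\frac{2\|w\|_{n/4}}{\theta Y}\le\rho .
\]
For $s=s_\pm$, the ratio of the maximum to the minimum of $\zeta^{2-2s/a}$ is at most $1/\min\zeta$. So \eqref{key} and \eqref{zlow} give $\|\tilde m\|_{q_\pm}\le CK^{1/2}$. Fix $K=K(n,Y,N)$ so large that this is at most $K$. Then $\tilde m\in\cK$.

Schauder's theorem gives a fixed point $m=\tilde m$. It is continuous, so $\zeta,F\in W^{2,q}$ for all $q<\infty$. The lower bound for $\zeta$ is \eqref{zlow}.
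\end{proof}

\subsection{Proof of (i)}
Choose $\varepsilon>0$ with $\|W_++\varepsilon\|_{n/4}\le\kappa_nY^2$. Fix $x\in M$ and a small $\delta>0$, and let $r=d(x,\cdot)$. Constants below are independent of $x$ and $\delta$.

Since $Y>0$, the Green's function $G$ of $L$ with pole $x$ satisfies $cr^{2-n}\le G\le Cr^{2-n}$. On $\Omega=M\setminus B(x,\delta)$ the metric $g_0=G^{4/(n-2)}g$ is scalar-flat, so it satisfies \eqref{Sob} by conformal invariance. Put
\[
w=\tfrac2{n-4}(W_++\varepsilon)G^{-8/(n-2)}.
\]
Then $\|w\|_{L^{n/4}(g_0)}\le\frac2{n-4}\kappa_nY^2=\theta^2Y^2/(4b)$. For $n/5\le t\le n/3$ we have $\int w^t\,dv_{g_0}\le C\int_M r^{8t-2n}\,dv_g\le C$.

Apply Lemma \ref{system} on $(\Omega,g_0)$, and put $f=F/\zeta$. Since $m\in W^{2,q}$, we have $\zeta\in W^{4,q}_{\rm loc}$ for all $q$, so the conformal transformation laws hold almost everywhere for $\hat g=\zeta^{4/(n-2)}g_0$. By \eqref{sys} and \eqref{feq},
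\begin{gather*}
J_{\hat g}=-m\zeta^{-4/(n-2)}=-f,\\
\Delta_{\hat g}f=\zeta^{-2n/(n-2)}\dv_{g_0}(\zeta^2\nabla f)=-(a+\beta)f^2-w\zeta^{-8/(n-2)}.
\end{gather*}
Thus \eqref{QJ} gives $Q_{\hat g}\le-w\zeta^{-8/(n-2)}$. Write $\hat g=h^{4/(n-4)}g$, that is, $h=(G\zeta)^{(n-4)/(n-2)}$. Then $Ph=\frac{n-4}2Q_{\hat g}h^p\le-(W_++\varepsilon)h$. Therefore
\begin{equation}\label{barrier}
(P+W)h\le-\varepsilon h,\qquad cr^{4-n}\le h\le Cr^{4-n}\qquad\text{in }\Omega .
\end{equation}

We return to the metric $g$. Let $u$ be as in (i). Then $\mu=(P+W)u$ is a nonnegative measure. Testing with a cutoff gives $\delta^4\mu(B(x,4\delta))\le C\int_{B(x,5\delta)}u$. So the left side of \eqref{L1} is at most $C\int_{B(x,5\delta)}u$.

Let $0\le\chi\le1$ vanish on $B(x,2\delta)$ and equal $1$ outside $B(x,3\delta)$, with $|\nabla^j\chi|\le C\delta^{-j}$. The function $\chi h\ge0$ lies in $W^{4,2}(M)$, so it is an admissible test function. The commutator $[P,\chi]$ is skew-adjoint of order three. Hence
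\[
0\le\int u\,(P+W)(\chi h)\le-\varepsilon\int\chi uh-\int h\,[P,\chi]u .
\]
With \eqref{barrier} this yields
\[
c\int\chi u\le C\delta^{4-n}\sum_{j\le3}\delta^{j-4}\int_{B(x,3\delta)}|\nabla^ju|\le C\delta^{-n}\int_{B(x,5\delta)}u .
\]
Letting $\delta\to0$ at a Lebesgue point $x$ of $u$ proves (i).

\subsection{Proof of (ii)}
If $\min u<0$, choose $t>0$ with $\min(u+t\varphi)=0$. By (i), $u+t\varphi\equiv0$. Then $(P+W)u=-t(P+W)\varphi$, which contradicts $(P+W)u\ge0$. So $u\ge0$, and (i) gives the conclusion.

If $\frac{n-4}2Q+W$ is semi-positive, take $\varphi=1$. If $P+W$ is positive definite, let $\varphi$ minimize $\frac12E(v)+\frac12\int Wv^2-\int v$ over $v\in\cC$. Then $(P+W)\varphi\ge1$, so $\varphi$ has a positive lower bound by (i). Smooth variations of both signs are therefore admissible. Hence $(P+W)\varphi=1$, and $\varphi$ is continuous.

\subsection{Asymptotic sharpness}
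Let $M_T=S^{n-1}\times\R/T\mathbb Z$, which has $J=a$ and $Q>0$. Let $T_0=2\pi/\sqrt{n-2}$ and $V_0=\operatorname{Vol}(M_{T_0})$. On $M_{T_0}$ the product metric minimizes the Yamabe quotient \cite{S}, so $Y(M_{T_0})=a^2V_0^{2/n}$.

Take $T=nT_0$. Then $Y(M_T)\ge Y(M_{T_0})$. Indeed, replacing a test function $\varphi$ by $(\sum\varphi^2)^{1/2}$, summed over the fibres of the covering, does not increase the energy and does not decrease the $L^{2n/(n-2)}$ norm.

On functions of the circle variable $t$ we have $P=(-\partial_t^2+\mu)^2-(n-2)^2$, where $\mu=(n^2-4n+8)/4$. Put
\[
\omega=2\pi/T,\quad\alpha=\sqrt{\mu+\omega^2},\quad\xi=\alpha+i\omega,\quad\eta=2\alpha\omega,\quad W=(n-2)^2+\eta^2 .
\]
Then $\xi^2=\mu+i\eta$ and $\eta^2=O(n)$. The periodic function $z(t)=\cosh(\xi t)/(2\xi\sinh(\xi T/2))$, $|t|\le T/2$, solves $(-\partial_t^2+\mu+i\eta)z=\delta_{T/2}$. So $u=-\operatorname{Im}z$ is continuous and solves $(P+W)u=\eta\,\delta_{T/2}\ge0$. But $u(T/2)=-\cosh(\alpha T/2)\,u(0)$, so $u$ is not positive, and (ii) fails. Consequently
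\[
\kappa_n\le\kappa_n^*\le\frac{\|W\|_{n/4}}{Y(M_T)^2}\le\frac{n^{4/n}W}{a^4}=\frac{16+o(1)}{n^2}.
\]
This completes the proof of Theorem \ref{T2}.\qed

\section{Existence}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $\lambda=Y_4^+$.

\emph{The case $\lambda<0$.} Let $I(u)=\frac12E(u)+\frac1{p+1}\int u^{p+1}$ on $\cC$. Its infimum on $\{\|u\|_{p+1}=t\}$ is $\frac\lambda2t^2+\frac{t^{p+1}}{p+1}$. So any minimizer of $I$ on $\cC$ attains $Y_4^+$ and has $\|u\|_{p+1}^{p-1}=|\lambda|$.

To obtain bounded potentials we truncate:
\[
I_k(u)=\tfrac12E(u)+\int\Phi_k(u)\le I(u),\qquad\Phi_k(t)=\int_0^t\tau\min(\tau,k)^{p-1}\,d\tau .
\]
For $k\ge k_0$ we have $\Phi_k(t)\ge\frac12k_0^{p-1}(t^2-k_0^2)$. If $k_0$ is large, G\aa rding's inequality shows that the $I_k$ are uniformly coercive on $\cC$. So they have minimizers $u_k\in\cC$, bounded in $H^2$.

Along a subsequence, $u_k\to u$ weakly in $H^2$ and almost everywhere. By weak lower semicontinuity of $E$ and Fatou's lemma,
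\[
I(u)\le\liminf I_k(u_k)\le\limsup I_k(u_k)\le\inf_\cC I .
\]
Thus $u$ minimizes $I$ and $E(u_k)\to E(u)$, so $u_k\to u$ strongly in $H^2$. In particular $u_k\ne0$ for large $k$. The bounded potentials $W_k=\min(u_k,k)^{p-1}$ satisfy
\[
\|W_k\|_{n/4}\le\|u_k\|_{p+1}^{p-1}\longrightarrow|\lambda|<\kappa_nY^2 .
\]

Minimality on $\cC$ gives $(P+W_k)u_k\ge0$. By Theorem \ref{T2}(i), $u_k$ has a positive lower bound for each large $k$. Variations of both signs are then admissible, so $Pu_k=-W_ku_k\le0$. Lemma \ref{sup} with $\Lambda=0$ bounds $\|u_k\|_\infty$ independently of $k$. For large $k$ we therefore have $u_k\le k$. Hence $Pu_k=-u_k^p$ and $I(u_k)=I_k(u_k)\le\inf_\cC I$. So $u_k$ is a smooth positive minimizer.

\emph{The case $\lambda\ge0$.} This case follows from the work quoted in the introduction, but Theorem \ref{T2} also gives a short proof. Let $S_n$ be the best constant in $S_n\|u\|_{p+1}^2\le\|\Delta u\|_2^2$ on $\R^n$. On the round sphere, $Y_4=S_n$ is attained by constants \cite{Be}. In any other conformal class, the solution of the Yamabe problem \cite{LP} gives $Y<Y(S^n)$ and a metric of unit volume with $J=Y/a$. Since \eqref{QJ} is an equality on the round sphere,
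\[
\lambda\le\tfrac{n-4}2(a+\beta)\,Y^2/a^2<\tfrac{n-4}2(a+\beta)\,Y(S^n)^2/a^2=S_n .
\]
Take a minimizing sequence $u_j\rightharpoonup u$ in $\cC$ with $\|u_j\|_{p+1}=1$, and put $t=\int u^{p+1}$. Recall that $\|v\|_{p+1}^2\le(S_n^{-1}+\varepsilon)E(v)+C_\varepsilon\|v\|_2^2$ for every $\varepsilon>0$ \cite{DHL}. Apply this to $v=u_j-u$. With the Brezis--Lieb lemma we get
\[
\lambda\ge\lambda t^{2/(p+1)}+S_n(1-t)^{2/(p+1)},
\]
which forces $t=1$. So $u$ is a minimizer, and $Pu\ge\lambda u^p\ge0$. By Theorem \ref{T2}(i) with $W=0$, $u$ has a positive lower bound, and hence $Pu=\lambda u^p$. Weak $H^2$ solutions of this equation are bounded \cite{DHL,ER}, so $u$ is smooth.

\emph{Uniqueness.} Let $-\kappa_nY^2/p<\lambda\le0$. Let $u,v>0$ solve $Pu=\lambda u^p$ and $Pv=\lambda'v^p$. From $\int uPv=\int vPu$ we see that $\lambda'$ has the sign of $\lambda$. After scaling $v$ we may assume $\lambda'=\lambda$. Put $t=\max(v/u)$, so that $z=tu-v\ge0$ has a zero. If $\lambda=0$, Theorem \ref{T2}(i) gives $z\equiv0$.

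If $\lambda<0$, then $\lambda\|v\|_{p+1}^{p+1}=E(v)\ge\lambda\|v\|_{p+1}^2$ gives $\|v\|_{p+1}\le1$, and likewise for $u$. Suppose $u\ne v$. After exchanging them if necessary, $t>1$. The potential $W=p|\lambda|u^{p-1}$ has $\|W\|_{n/4}\le p|\lambda|<\kappa_nY^2$. The convexity inequality $v^p\ge u^p+pu^{p-1}(v-u)$ gives
\[
(P+W)z\ge|\lambda|(p-1)(t-1)u^p>0 .
\]
Since $z\ge0$ has a zero, this contradicts Theorem \ref{T2}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The hypotheses imply $Y>0$. It suffices to show that $E_0(\varphi):=E(\varphi)-\frac{n-4}2\int Q\varphi^2\ge0$, because then $Y_4^+\ge-\frac{n-4}2\|Q_-\|_{n/4}$. Put
\[
\mathcal H=\int|\nabla^2\varphi|^2,\qquad\mathcal A=\int A(\nabla\varphi,\nabla\varphi),\qquad\mathcal J=\int J|\nabla\varphi|^2\ge0 .
\]
Bochner's formula $\int(\Delta\varphi)^2=\mathcal H+(n-2)\mathcal A+\mathcal J$ gives
\[
E_0=\tfrac{n-6}{n-2}\int(\Delta\varphi)^2+\tfrac4{n-2}(\mathcal H+\mathcal J)+(n-2)\mathcal J .
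\]
This settles $n\ge6$. For $n=5$ it reads $E_0=\mathcal H-\mathcal A+4\mathcal J$.

Let $n=5$. Choose a smooth $w>Q_-$ with $\|w\|_{5/4}<2\kappa_5Y^2$, and let $f>0$ solve $Lf=w$. Testing with $f^{1/2}$ and using $J\ge0$ gives $\frac89Y\|f\|_{5/2}\le\|w\|_{5/4}$. So $\|f\|_{5/2}\le Y/2$. The definition of $Y$, applied to $|\nabla\varphi|$, then gives $2\int f|\nabla\varphi|^2\le\mathcal H+\frac32\mathcal J$.

The function $\sigma=J+f>0$ satisfies
\[
2|A|^2\le-\Delta J+\tfrac52J^2+w\le-\Delta\sigma+\tfrac52J\sigma .
\]
Integration by parts and Cauchy's inequality give $-\int\sigma^{-1}\Delta\sigma\,|\nabla\varphi|^2\le\mathcal H$. Therefore
\[
4\mathcal A\le\int\Big(\frac{2|A|^2}\sigma+2\sigma\Big)|\nabla\varphi|^2\le\mathcal H+\tfrac92\mathcal J+2\int f|\nabla\varphi|^2\le2\mathcal H+6\mathcal J ,
\]
and $E_0\ge0$.
\end{proof}

\section{An equation with no nontrivial nonnegative solution}

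To prove Theorem \ref{T3} we first replace $P$ by $P-V$ for a suitable potential $V\ge0$. In Section \ref{waves} we realize $P-V$ as a limit of Paneitz operators.

\begin{lemma}\label{Liou}
Let $v\ge0$ be a bounded solution of $\Delta^2v=v-v^p$ on $\R^n$. If $v^{p-1}\le\frac12$ on a half-space $H$, then $v\equiv0$.
\end{lemma}

\begin{proof}
Let $\psi=\exp(-\tau\sqrt{1+|x|^2})$, with $\tau>0$ so small that $|\Delta^2\psi|\le\psi/4$. Convolving the equation with $\psi$ gives
\begin{equation}\label{conv}
\tfrac34\,\psi*v\le\psi*v^p .
\end{equation}
The function $v$ is $C^4$ with bounded derivatives. Interior estimates for $\Delta^2v=(1-v^{p-1})v$ give $v+|\nabla v|+|\nabla^2v|\le C\psi*v$.

We draw two consequences. First, $v^p\le v/2$ on $H$, so \eqref{conv} gives $\psi*v\le C\psi*\one_{\R^n\setminus H}$. Hence
\begin{equation}\label{decay}
v(y)\le C\exp\big(-\tfrac\tau2d(y,\R^n\setminus H)\big).
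\end{equation}
Second, put $e=v^{p+1}$ and $\mathcal D=v^2+|\nabla v|^2+|\nabla^2v|^2$. By \eqref{conv}, Cauchy--Schwarz and the boundedness of $v$,
\begin{equation}\label{De}
\mathcal D\le C(\psi*v^p)^2\le C\,\psi*e .
\end{equation}

We now show that $v$ cannot decay faster than polynomially unless it vanishes. Let $N>n$ and $R\ge1$, and put
\[
\varrho=(R^2+|x|^2)^{1/2},\qquad\phi=\varrho^{-N},\qquad\omega=\varrho^{-N-2}.
\]
The operator $Xv=2\nabla\phi\cdot\nabla v+v\Delta\phi$ is skew-adjoint, and $[\Delta,X]v=4\partial_i(\phi_{ij}v_j)+v\Delta^2\phi$. Multiply the equation by $Xv$ and integrate by parts. Since $1-\frac2{p+1}=\frac4n$, we get
\begin{equation}\label{virial}
0=\int\Big(4\phi_{ij}v_{ik}v_{jk}+\tfrac4n\,e\,\Delta\phi+4\phi_{ijk}v_{ik}v_j+v\,\Delta v\,\Delta^2\phi\Big).
\end{equation}
Here
\[
\phi_{ij}=N\omega\big((N+2)x_ix_j\varrho^{-2}-\delta_{ij}\big).
\]
If $R$ is large in terms of $N$, then $|\nabla^3\phi|+|\nabla^4\phi|\le\omega$ and $|\nabla\log\omega|\le\tau/2$. The last bound gives $\psi*\omega\le C\omega$, so $\int\omega\mathcal D\le C\int\omega e$ by \eqref{De}. Thus \eqref{virial} implies
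\[
(N+2)\int|x|^2\varrho^{-2}\,\omega e\le C_1\int\omega e ,
\]
with $C_1$ independent of $N$ and $R$. Fix $N>\max(n,4C_1)$, and then fix $R$. Since $|x|^2\varrho^{-2}\ge\frac12$ for $|x|\ge R$, we obtain $\int\omega e\le2\int_{|x|<R}\omega e$.

The same inequality holds for every translate of $v$. So for each compact set $K$ and all $y$,
\[
\int_Ke\le C_K(1+|y|)^{N+2}\sup_{B(y,R)}e .
\]
Let $y\to\infty$ along the inner normal of $H$. By \eqref{decay} the right side tends to zero.
\end{proof}

\begin{proposition}\label{model}
Suppose that $(M,g)$ contains a Euclidean ball $B_2$ of radius $2$. Denote the concentric balls by $B_r$, and let $B=B_1$. For all large $\Lambda$, the only weak solution $u\in\cC$ of
\[
Pu+u^p=\Lambda\one_{M\setminus B}\,u
\]
is $u=0$.
\end{proposition}

\begin{proof}
Suppose there are nonzero solutions along a sequence $\Lambda\to\infty$. We omit the index and pass to subsequences freely. By Lemma \ref{sup} each $u$ is bounded, hence in $W^{4,q}$ for all $q<\infty$. Put $\varepsilon=\Lambda^{-1/4}$, $v=\Lambda^{-1/(p-1)}u$ and $S=\max v>0$. Then
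\begin{equation}\label{veq}
\varepsilon^4Pv+v^p=\one_{M\setminus B}\,v .
\end{equation}

\emph{Step 1: $S$ is bounded.} Otherwise, rescale $v/S$ about a maximum point at length scale $\varepsilon S^{-(p-1)/4}$. In the limit we get a solution of $\Delta^2U=-U^p$ on $\R^n$ with $0\le U\le U(0)=1$. Testing with a cutoff $\chi(x/R)$ gives $R^{-n}\int_{|x|<R}U^p=O(R^{-4})$. Testing with $\chi(x/R)|x|^{4-n}$ gives $U(0)\le CR^{-n}\int_{|x|<2R}U$. The right side tends to $0$, a contradiction.

Consequently, rescalings of $v$ at scale $\varepsilon$ are locally bounded in $W^{4,q}$ for all $q$, and interior estimates give
\begin{equation}\label{loc}
\sum_{j\le3}\varepsilon^j|\nabla^jv(y)|\le C\varepsilon^{-n}\int_{B(y,\varepsilon)}v\qquad(y\in M).
\end{equation}

\emph{Step 2: $v$ is small near some point of $\partial B$.} Testing \eqref{veq} with a cutoff supported in $B$ gives $\int_{B_{1/2}}v^p\le C\varepsilon^4$.

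Let $\bar v(r)$ be the mean of $v$ over $\partial B_r$. In $B$ we have $\Delta^2\bar v\le0$, so $\Delta\bar v$ is nonincreasing in $r$. So is $n\bar v'(r)/r$, which is the average of $\Delta\bar v$ over $B_r$. Thus $\bar v$ is a nonnegative concave function of $r^2$, and $\bar v(r)/r^2$ is nonincreasing. It follows that
\[
\sigma:=\max_{1/2\le r\le1}\bar v(r)\le C\int_{B_{1/2}}v\longrightarrow0 .
\]
Choose $R\to\infty$ so slowly that $R\varepsilon\to0$ and $R^n\sigma\to0$. Averaging over $\partial B$, we find $y\in\partial B$ with
\[
\varepsilon^{-n}\int_{B\cap B(y,R\varepsilon)}v\le CR^n\sigma\longrightarrow0 .
\]
A limit $U$ of $v(y+\varepsilon x)$ therefore vanishes on the half-space that is the limit of the rescaled balls $B$. Hence $U$ solves $\Delta^2U=U-U^p$ on all of $\R^n$, and $U\equiv0$ by Lemma \ref{Liou}. So there are radii $\delta\to0$ with $\delta/\varepsilon\to\infty$ such that $v^{p-1}<\frac12$ on $B(y,4\delta)$.

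\emph{Step 3: smallness propagates.} On the connected set $M\setminus B_{1+2\delta}$ consider the continuous function $x\mapsto\max_{\overline B(x,\delta)}v^{p-1}$. By Step 2 it is less than $\frac12$ somewhere.

Suppose that it equals $\frac12$ at some $x$, with the maximum attained at $z\in\overline B(x,\delta)$. Rescale about $z$ at scale $\varepsilon$. Since $d(z,B)\ge\delta\gg\varepsilon$, the limit $U$ solves $\Delta^2U=U-U^p$ on $\R^n$. The limit of the rescaled balls $B(x,\delta)$ contains a half-space, on which $U^{p-1}\le\frac12$. But $U(0)^{p-1}=\frac12$, contradicting Lemma \ref{Liou}. So for large $\Lambda$ we have $v^{p-1}<\frac12$ on $M\setminus B_{1+2\delta}$.

\emph{Step 4: conclusion.} Write $O(\varepsilon^\infty)$ for a quantity that is $O(\varepsilon^N)$ for every $N$. On $M\setminus B_{9/8}$ we now have $v\le2\varepsilon^4Pv$. For a fixed cutoff $\chi\ge0$ supported there, this gives $\int\chi v\le C\varepsilon^4\int_{\operatorname{supp}\chi}v$. Iterating with nested cutoffs gives $\int_{M\setminus B_{5/4}}v=O(\varepsilon^\infty)S$. By \eqref{loc},
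\begin{equation}\label{tiny}
|\nabla^jv|=O(\varepsilon^\infty)S\qquad\text{on }M\setminus B_{3/2},\quad0\le j\le3 .
\end{equation}

Multiply \eqref{veq} by $Zv=x\cdot\nabla v+\frac{n-4}2v$ and integrate over $B_{3/2}$. By the Pohozaev identity, $Zv\,\Delta^2v$ is the divergence of an expression quadratic in $v,\dots,\nabla^3v$. Also $v^pZv=\dv(xv^{p+1})/(p+1)$ and $vZv=\frac12\dv(xv^2)-2v^2$. The boundary terms on $\partial B_{3/2}$ are controlled by \eqref{tiny}, and we obtain
\[
\tfrac12\int_{\partial B}v^2+2\int_{B_{3/2}\setminus B}v^2=O(\varepsilon^\infty)S^2 .
\]
Together with \eqref{tiny}, this gives $\int_{M\setminus B}v^2=O(\varepsilon^\infty)S^2$. Testing \eqref{veq} with $v$ gives $E(v)\le\varepsilon^{-4}\int_{M\setminus B}v^2$.

There is a constant $C$ such that
\[
C^{-1}\|\varphi\|_2^2\le E(\varphi)+C\int_{M\setminus B}\varphi^2\qquad(\varphi\in H^2).
\]
Otherwise, G\aa rding's inequality and weak compactness would produce $\varphi\ne0$ supported in $\overline B$ with $\int(\Delta\varphi)^2=E(\varphi)\le0$, which is impossible. Hence $\|v\|_2=O(\varepsilon^\infty)S$. Now \eqref{loc} gives $S=O(\varepsilon^\infty)S$, a contradiction.
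\end{proof}

\section{Proof of Theorem \ref{T3}}\label{waves}

Expanding $D^2$, where $D=-\Delta+\frac{n-4}2J$, shows that
\begin{equation}\label{fact}
P=D^2+\dv\big((4A-2Jg)\nabla\,\cdot\,\big)+(n-4)(J^2-|A|^2).
\end{equation}
Thus the quadratic form of $P$ involves only two derivatives of the metric.

Let $V\in L^\infty(M)$. We say that a sequence of smooth metrics $g_k$ \emph{generates $V$} if it is bounded in $C^2$, converges to $g$ in $C^1$, and
\[
J_k\to J\ \text{uniformly},\qquad A_k\rightharpoonup A,\qquad|A_k|^2\rightharpoonup|A|^2+\frac V{n-4}.
\]
The last two limits are weak-$*$ in $L^\infty$, and the subscript $k$ refers to $g_k$.

\begin{lemma}\label{gen}
Every nonnegative $V\in L^\infty(M)$ is generated by some sequence.
\end{lemma}

\begin{proof}
Suppose first that $V=(n-4)\psi^2$ with $\psi$ smooth. Take finitely many smooth functions $\chi_i$, supported in small charts, with $\sum\chi_i^2=1$. In the $i$th chart choose a coordinate function $x_i$ and orthonormal one-forms $e_i,e_i'$ orthogonal to $dx_i$. Put $\tau_i=e_i\otimes e_i-e_i'\otimes e_i'$. Then $\operatorname{tr}\tau_i=0$, $\tau_i(\nabla x_i,\cdot)=0$ and $|\tau_i|^2=2$. After multiplying the $x_i$ by constants, we may assume that $|dx_i|\ne|dx_j|$ on $\operatorname{supp}\chi_i\cap\operatorname{supp}\chi_j$ for $i\ne j$. Define
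\[
g_k=g+\frac{2(n-2)}{k^2}\,\psi\sum_i\chi_i|dx_i|^{-2}\cos(kx_i)\,\tau_i .
\]
The difference $h=g_k-g$ is $O(1/k)$ in $C^1$ and is bounded in $C^2$. So in local coordinates
\[
(\Ric_k-\Ric)_{\alpha\beta}=\tfrac12g^{\mu\nu}\big(\partial_\mu\partial_\alpha h_{\beta\nu}+\partial_\mu\partial_\beta h_{\alpha\nu}-\partial_\mu\partial_\nu h_{\alpha\beta}-\partial_\alpha\partial_\beta h_{\mu\nu}\big)+O(1/k).
\]
By the properties of $\tau_i$, only the third term contributes at order one. Hence
\[
J_k=J+O(1/k),\qquad A_k=A+\psi\sum_i\chi_i\cos(kx_i)\,\tau_i+O(1/k).
\]
By the Riemann--Lebesgue lemma, $\cos(kx_i)\rightharpoonup0$ and $\cos(kx_i)\cos(kx_j)\rightharpoonup\frac12\delta_{ij}$ on the relevant supports. So $A_k\rightharpoonup A$ and $|A_k|^2\rightharpoonup|A|^2+\psi^2$.

For general $V$, approximate $(V/(n-4))^{1/2}$ boundedly and almost everywhere by smooth functions $\psi$, and take a diagonal sequence. This is possible because $\limsup_k\|g_k-g\|_{C^2}\le C\|\psi\|_\infty$ and the weak-$*$ topology is metrizable on bounded sets.
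\end{proof}

\begin{lemma}\label{transfer}
Let $g$ be as in Proposition \ref{model}, and let $V=\Lambda\one_{M\setminus B}$ with $\Lambda$ sufficiently large. If $g_k$ generates $V$, then for all large $k$ the class $[g_k]$ contains no metric of constant $Q$-curvature.
\end{lemma}

\begin{proof}
Choose a smooth $\varphi>0$ on $M$ that equals $2-|x|^4$ on $B$. Then $P\varphi=-8n(n+2)$ on $B$. Fix $\Lambda$ so large that Proposition \ref{model} applies and $(P-V)\varphi\le-2$ on $M$.

By \eqref{fact} and the $C^2$ bound, G\aa rding's inequality holds for $P_k$ uniformly in $k$. By \eqref{fact} and the compactness of $H^2\subset H^1$,
\begin{equation}\label{weak}
u_k\rightharpoonup u\text{ in }H^2\quad\Longrightarrow\quad\int\eta\,P_ku_k\,dv_k\to\int u\,(P-V)\eta\,dv\quad\text{for all }\eta\in C^\infty(M).
\end{equation}

\emph{A positive subsolution for $P_k$.} Fix $C_0$ so that $P-V+C_0$ and the $P_k+C_0$ are uniformly coercive. Solve
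\[
(P_k+C_0)\varphi_k=(P-V+C_0)\varphi .
\]
The $\varphi_k$ are bounded in $H^2$, and $\varphi_k\rightharpoonup\varphi$ by \eqref{weak}.

We claim that the convergence is uniform. Put $\psi_k=D_k\varphi_k$, which is bounded in $L^2$. By \eqref{fact},
\[
D_k\psi_k=\dv_kX_k+f_k,\qquad|X_k|\le C|\nabla\varphi_k|,\quad|f_k|\le C(1+|\varphi_k|).
\]
The second-order $L^q$ estimates for $D_k$ are uniform in $k$. For $q>n$ they give
\[
\|\psi_k\|_{W^{1,q}}+\|\varphi_k\|_{W^{2,q}}\le C\big(1+\|\psi_k\|_q+\|\varphi_k\|_{W^{1,q}}\big).
\]
By interpolation, the right side can be replaced by $C(1+\|\psi_k\|_2+\|\varphi_k\|_2)$, which is bounded. This proves the claim. So for large $k$,
\[
0<\varphi_k\le C,\qquad P_k\varphi_k=(P-V)\varphi+C_0(\varphi-\varphi_k)\le-1 .
\]

\emph{Passing to the limit.} Suppose that $P_ku_k=\lambda_ku_k^p$ with $u_k>0$ smooth, for infinitely many $k$. Then
\[
\lambda_k\int u_k^p\varphi_k\,dv_k=\int u_kP_k\varphi_k\,dv_k\le-\int u_k\,dv_k .
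\]
So $\lambda_k<0$. After scaling $u_k$ we have $\lambda_k=-1$ and $\|u_k\|_1\le C\|u_k\|_p^p$.

Testing the equation with $u_k$ gives $\|u_k\|_{H^2}^2+\|u_k\|_{p+1}^{p+1}\le C\|u_k\|_2^2$. By H\"older's inequality, $u_k$ is bounded in $H^2$. By interpolation, $\|u_k\|_{H^2}\le C\|u_k\|_1$. Therefore
\[
\|u_k\|_1\le C\|u_k\|_p^p\le C\|u_k\|_1^p ,
\]
and $\|u_k\|_1\ge c>0$. A subsequence converges weakly in $H^2$ and strongly in $L^p$ to some $u\in\cC\setminus\{0\}$. By \eqref{weak}, $Pu+u^p=Vu$. This contradicts Proposition \ref{model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It follows from the definition that $Y$ is continuous when the metrics converge uniformly and their scalar curvatures converge in $L^{n/2}$.

In normal coordinates at a point, replace $g$ by $g+\chi(x/r)(g_{\rm Eucl}-g)$, where $\chi$ is a cutoff equal to $1$ near $0$. Since $g-g_{\rm Eucl}=O(|x|^2)$, these metrics are bounded in $C^2$ and converge to $g$ in $C^1$ as $r\to0$. They agree with $g$ outside shrinking balls, so their scalar curvatures converge in $L^{n/2}$. By a diagonal argument we may therefore assume that $g$ is flat on some ball. After scaling by a constant, that ball has radius $2$.

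Let $V$ be as in Lemma \ref{transfer}, and let $g_k$ generate $V$ (Lemma \ref{gen}). Then $g_k\to g$ in $C^1$ and $Y(g_k)\to Y(g)$. Suppose that for infinitely many $k$ there were a smooth metric $g_k'$ with $\|g_k'-g_k\|_{C^2}<1/k$ that is conformal to a metric of constant $Q$-curvature. These metrics would also generate $V$, contradicting Lemma \ref{transfer}. Discarding finitely many terms completes the proof.
\end{proof}

\begin{thebibliography}{GHL}

\bibitem[Be]{Be} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. 138 (1993), 213--242.

\bibitem[BPS]{BPS} R. G. Bettiol, P. Piccione and Y. Sire, \emph{Nonuniqueness of conformal metrics with constant $Q$-curvature}, Int. Math. Res. Not. (2021); arXiv:1806.01373.

\bibitem[Bu]{Bu} G. A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989), 90--96.

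\bibitem[DHL]{DHL} Z. Djadli, E. Hebey and M. Ledoux, \emph{Paneitz-type operators and applications}, Duke Math. J. 104 (2000), 129--169.

\bibitem[ER]{ER} P. Esposito and F. Robert, \emph{Mountain pass critical points for Paneitz--Branson operators}, Calc. Var. Partial Differential Equations 15 (2002), 493--517.

\bibitem[GHL]{GHL} M. J. Gursky, F. Hang and Y.-J. Lin, \emph{Riemannian manifolds with positive Yamabe invariant and Paneitz operator}, Int. Math. Res. Not. (2016); arXiv:1502.01050.

\bibitem[GM]{GM} M. J. Gursky and A. Malchiodi, \emph{A strong maximum principle for the Paneitz operator and a non-local flow for the $Q$-curvature}, J. Eur. Math. Soc. 17 (2015), 2137--2173.

\bibitem[H]{H} F. Hang, \emph{A remark on the fourth order $Q$ curvature on manifolds with dimension at least $5$}, arXiv:2608.30073.

\bibitem[HY1]{HY1} F. Hang and P. C. Yang, \emph{Sign of Green's function of Paneitz operators and the $Q$ curvature}, Int. Math. Res. Not. (2015); arXiv:1411.3924.

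\bibitem[HY2]{HY2} F. Hang and P. C. Yang, \emph{$Q$-curvature on a class of manifolds with dimension at least $5$}, Comm. Pure Appl. Math. 69 (2016), 1452--1491.

\bibitem[LP]{LP} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987), 37--91.

\bibitem[Li]{Li} M. Li, \emph{On the positivity of Yamabe invariant and Paneitz operator}, arXiv:2608.09279.

\bibitem[S]{S} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\end{thebibliography}
\end{document}
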